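# The Yoccoz Function and the Complex Brjuno Function

Claude

*Autonomous unpublished manuscript*

**Abstract**

Marmi, Moussa and Yoccoz extended the Brjuno function to a holomorphic function $\mathcal B$ on the upper half plane. They showed that $\operatorname{Re}\mathcal B$ is bounded, continuous at the irrationals, and jumps by $\pi/q$ at $p/q$. They expected $i\mathcal B$ to describe the singularities of $\log U$, where $U$ is the Yoccoz function of the quadratic family.

We prove that $\log U(e^{2\pi i\tau})-i\mathcal B(\tau)$ is $1/2$–Hölder continuous up to the real axis. This establishes the Marmi–Moussa–Yoccoz conjecture on the size of quadratic Siegel disks for all rotation numbers. We also sharpen their boundary theorem by a remainder estimate, uniform in $p/q$, and show that it holds for $\arg U$ as well.

The proof starts from a lower bound of order $N^{-2}$ for the distance between the unit circle and the multiplier of a quadratic polynomial with $N$ postcritical points.

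## 1. Introduction

### 1.1 The real and complex Brjuno functions

Let $x$ be irrational, with convergents $p_n/q_n$. Put $\beta_{-1}=1$ and $\beta_n=|q_nx-p_n|$. The *Brjuno function* is

$$B(x)=\sum_{n\ge0}\beta_{n-1}\log\frac{\beta_{n-1}}{\beta_n},\tag{1.1}$$

and $x$ is a *Brjuno number* if $B(x)<\infty$. The *complex Brjuno function* $\mathcal B$ of [MMY2] is the periodized Cauchy transform of $B$. Thus, for $\tau$ in the upper half plane $\mathbb H$,

$$\mathcal B'(\tau)=\frac1\pi\int_{\mathbb R}\frac{B(x)\,dx}{(x-\tau)^2}.\tag{1.2}$$

At Brjuno numbers $\operatorname{Im}\mathcal B$ has non-tangential limit $B$ ([MMY2], Theorem 5.19). The main theorem of [MMY2] states that $\operatorname{Re}\mathcal B$ is bounded, extends continuously to the irrationals, and has a decreasing jump of $\pi/q$ at each $p/q$. It was carried over to the $k$–Brjuno functions in [LMPS]. The local regularity of $B$ itself is studied in [BM, JM].

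### 1.2 The Yoccoz function

Write $e(\tau)=e^{2\pi i\tau}$ and

$$\lambda=e(\tau),\qquad f(z)=f_\tau(z)=\lambda(z-z^2),\qquad z_n=f^n(1/2).$$

The *Yoccoz function* $U(\lambda)=\lim\lambda^{-n}z_n$ is holomorphic, bounded and without zeros in the unit disk. For $0<|\lambda|<1$, the normalized linearizing map is univalent on the disk of radius $|U|$ and sends $\lambda^nU$ to $z_n$. At $e(x)$, $x\in\mathbb R$, the non-tangential limit of $|U|$ is the conformal radius $r(x)$ of the Siegel disk ([Yo], Chapter II). We set

$$\mathcal L(\tau)=\log U(e(\tau)),\qquad \Upsilon=B+\log r .$$

It was conjectured in [MMY1] that $\Upsilon$ extends from the Brjuno numbers to a $1/2$–Hölder function on $\mathbb R$. This was one motivation for [MMY2], where a numerical plot also suggests that $\arg U$ behaves like $\operatorname{Re}\mathcal B$. Further numerical evidence is given in [Ca].

Yoccoz [Yo] proved that $\Upsilon$ is bounded below. Buff and Chéritat proved that it is bounded [BC1] and has a continuous extension [BC2]. Cheraghi and Chéritat [CC] proved the conjecture for the restriction of $\Upsilon$ to the numbers of sufficiently high type, a set of measure zero. The a priori bounds of Dudko and Lyubich [DL] cover all rotation numbers, and Lim [Li] used them to bound the analogue of $\Upsilon$ for renormalized maps. To our knowledge, no Hölder exponent had been obtained on the whole line, and $\arg U$ was not known to be bounded.

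### 1.3 Main results

**Theorem 1.1.** *There is a constant $C$ such that*

$$|\mathcal L'(\tau)-i\mathcal B'(\tau)|\le C(\operatorname{Im}\tau)^{-1/2},\qquad\tau\in\mathbb H .$$

*Hence $\mathcal L-i\mathcal B$ extends to a $1/2$–Hölder function on $\overline{\mathbb H}$, and $\Upsilon$ extends to a $1/2$–Hölder function on $\mathbb R$.*

The exponent cannot be increased, by a result of Buff and Chéritat (see the introduction of [CC]).

**Theorem 1.2.** *Let $A(\tau)$ be either $\operatorname{Re}\mathcal B(\tau)$ or $\arg U(e(\tau))$. For every reduced fraction $p/q$ there is a real number $a_{p/q}$ such that*

$$\Big|A(\tau)-a_{p/q}-\frac1q\arg\Big(\tau-\frac pq\Big)\Big|\le C\,\Big|\tau-\frac pq\Big|^{1/2}$$

*for $\tau\in\mathbb H$, $|\tau-p/q|\le q^{-2}$. The constant $C$ is independent of $p/q$.*

Theorem 1.2 contains the main theorem of [MMY2], for both functions. The case $q=1$ gives boundedness. The convergents of an irrational number give continuity at that number. The term $q^{-1}\arg(\tau-p/q)$ gives the jumps.

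### 1.4 Summary of the contents

In Section 2 we show, by counting hyperbolic area, that the first $N$ postcritical points move holomorphically when $\operatorname{Im}\tau>-c/N^2$.

In Section 3 we use this motion to construct coordinates, holomorphic in $\tau$ near $p/q$, in which the first $q$ iterates of $f$ are close to rotations. For real $\tau$ they play a role similar to that of the pseudo-Siegel disks of [DL], whose results we do not use. Holomorphic motions were applied to conformal radii in [BC1, BC2], on parameter disks of radius $q^{-3}$. Here the radius is of order $q^{-2}$.

In Section 4 we obtain a uniform normal form. Its coordinate is given by Chéritat's parabolic explosion (see [BC1]).

In Section 5 we estimate $\mathcal L'$ in small horodisks. The use of harmonicity to exploit one-sided bounds on conformal radii goes back to [ABC].

In Section 6 we estimate $\mathcal B'$ and prove the two theorems. The Appendices collect the classical tools, labelled (A1)–(A5), and a consequence of Grunsky's inequality.

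Throughout, $y=\operatorname{Im}\tau$ and $\mathbb H_T=\{\operatorname{Im}\xi>T\}$. The *height* of a point is its imaginary part. The letters $c,C$ denote positive absolute constants. The constants in $O$, $\lesssim$, $\asymp$ are absolute unless a dependence is indicated. Hyperbolic metrics have curvature $-1$, and we often omit the sign of composition.

## 2. Postcritically finite parameters

**Proposition 2.1.** *If the sequence $(z_n)_{n\ge1}$ takes at most $N$ values, then $\operatorname{Im}\tau\le-1/(1600N^2)$.*

*Proof.* The origin is repelling (A5), so $\eta=-\operatorname{Im}\tau>0$. Let $X=\mathbb C\setminus\{0,z_1,z_2,\dots\}$ and let $m$ be its hyperbolic area. Then $m(X)\le2\pi N$. Choose a $1$–periodic universal covering $\Pi:\mathbb H\to X$ with $\Pi(\zeta)\sim\text{const}\cdot e(\zeta)$ at $i\infty$.

The map $f:f^{-1}X\to X$ is a covering and $f^{-1}X\subset X$. Hence there is a holomorphic $g:\mathbb H\to\mathbb H$ with

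$$f\,\Pi\, g=\Pi,\qquad g(\zeta)=\zeta-\tau+\sum_{n\ge1}g_ne(n\zeta).$$

By Schwarz's lemma $\operatorname{Im}(g(\zeta)-\zeta)>0$. Therefore $|g_n|\le2\eta$ and

$$|g'(\zeta)-1|\le\frac{\eta}{\pi(\operatorname{Im}\zeta)^2}.\tag{2.1}$$

Let $d$ be the least number such that $\Pi$ is injective on $\mathbb H_d/\mathbb Z$. This set has area $1/d$, so $d\ge1/(2\pi N)$. By Shimizu's lemma $d\le1$. It suffices to prove that $\eta\ge d^2/40$. Assume the contrary. Then $g$ is injective on $\mathbb H_{d/2}$, by (2.1).

There are points $a,b$ of height $d$, distinct modulo $\mathbb Z$, and a deck transformation $\gamma$ with $\gamma a=b$. The points $g(a),g(b)$ lie in $\mathbb H_d$ and are distinct modulo $\mathbb Z$, so $\Pi g(a)\ne\Pi g(b)$. Since $f\Pi g\gamma=f\Pi g$, it follows that

$$\Pi g\gamma=1-\Pi g.\tag{2.2}$$

Put $O=\Pi(\mathbb H_{d/2})$ and $O'=\Pi g(\mathbb H_{d/2})$. Then $O'\subset O$ and $f(O')=O$. Consider the rectangle

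$$|\operatorname{Re}(\zeta-a)|<d/4,\qquad d<\operatorname{Im}\zeta<5d/4 .$$

It has hyperbolic area $1/10$ and $\Pi$ is injective on it. It lies within distance $\log2$ of $a$, so its image under $\gamma$ lies in $\mathbb H_{d/2}$. By (2.2), every point of its projection has two preimages in $O'$. Thus

$$(f^*m)(O')-m(O')\ge(f^*m)(O')-m(O)\ge1/10.\tag{2.3}$$

Let $dA$ be hyperbolic area on $\mathbb H$, and let $\|g'\|\le1$ be the hyperbolic derivative. The map $\Pi g$ pulls $f^*m-m$ back to $(1-\|g'\|^2)\,dA$. So the left side of (2.3) is at most

$$\int_{\mathbb H_{d/2}/\mathbb Z}(1-\|g'\|^2)\,dA=\int_E dA,\qquad E=\big(\mathbb H_{d/2}\setminus g(\mathbb H_{d/2})\big)/\mathbb Z .$$

The mean of $|g'|^2$ on each horizontal line is at least $1$, and $\operatorname{Im}(g(\zeta)-\zeta)\to\eta$ at $i\infty$. Hence the Euclidean area of $E$ is at most $\eta$. Its hyperbolic area is then at most $4\eta/d^2<1/10$, which contradicts (2.3). $\square$

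## 3. Charts attached to a rational number

Fix a reduced fraction $p/q$ and use the parameter

$$s=q(q\tau-p),\qquad\text{so that}\quad q\tau=p+s/q,\quad\operatorname{Im}s=q^2y .$$

A *chart* on $\mathbb H_T$ is a map $\psi(\xi)=\tilde\psi(e(\xi/q))$, where $\tilde\psi$ is univalent on $\{|w|<e^{-2\pi T/q}\}$ and $\tilde\psi(0)=0$. We include the origin in the image of a chart. Maps read in charts commute with translation by $q$.

### 3.1 The linearizing chart

For $\operatorname{Im}s>0$ the linearizing map gives a chart $\Psi_s$ on $\mathbb H$ with

$$\tilde\Psi_s'(0)=U(\lambda),\qquad f\Psi_s(u)=\Psi_s(u+q\tau),\qquad z_n=\Psi_s(nq\tau)\quad(n\ge1).$$

**Lemma 3.1.** *If $0<|s|^2\le\operatorname{Im}s$ and $t\ge1$, then*

$$|\Psi_s(it|s|)-1/2|\le C(t)\,|s|\,|\Psi_s'(it|s|)|.$$

*Proof.* The lattice $q\mathbb Z+q\tau\mathbb Z$ has covolume $\operatorname{Im}s$, and $s$ is a primitive vector. So all its nonzero vectors have length at least $|s|$. For large $n$, the open disk of radius $|s|$ about $(n+1)q\tau$ lies in $\mathbb H$, and its image avoids the critical values $z_1,\dots,z_n$ of $f^n$. Lifting by $f^n$, we extend $\Psi_s$ univalently to the disk of radius $|s|/2$ about $q\tau$.

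For $u=i|s|/4$, Koebe's theorem now gives $|\Psi_s(u+q\tau)-z_1|\lesssim|s||\Psi_s'(u+q\tau)|$. Since $f(z)-z_1=\frac12(z-\frac12)f'(z)$, this is the required inequality at $u$. It passes to $it|s|$ by (A1). $\square$

### 3.2 A holomorphic family of charts

Let $c_0=10^{-5}$ and $\Delta=\{|s|<4,\ \operatorname{Im}s>-c_0\}$.

**Proposition 3.2.** *There are charts $\psi_s$ on $\mathbb H$, holomorphic in $s\in\Delta$, with the following properties. Write $\tilde\psi_s'(0)=e^{S(\tau)}$, with $S=S_{p/q}$ holomorphic.*

*(i) The map $f^q$ is injective on the image of $\psi_s$. There is a map $F_s$ with $f\psi_s=\psi_sF_s$ whose iterates $F_s^n$, $n\le q$, are defined on $\mathbb H_C$. There $F_s^n(\xi)-\xi-nq\tau$ is $O(1)$, and it tends to $0$ at $i\infty$.*

*(ii) If $f^q$ is injective on a simply connected domain $\Omega\ni0$, then the conformal radius of $\Omega$ at $0$ satisfies $\log\operatorname{rad}\Omega\le\operatorname{Re}S+C/q$.*

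*(iii) At $s=i$ one has $\operatorname{Re}S=\operatorname{Re}\mathcal L+O(1/q)$.*

*(iv) For every $T\ge C$ there is $c(T)>0$, independent of $p/q$, such that for all real $x$*

$$\max_{|\xi-x-iT|\le1}|F_0^q(\xi)-\xi-pq|\ge c(T).$$

### 3.3 Proof of Proposition 3.2

For bounded $q$ take $\tilde\psi_s(w)=\varepsilon w$ with $\varepsilon$ small. Property (ii) holds because $1/2\notin\Omega$, and the others follow from compactness. So we assume that $q$ is large.

**3.3.1 The holomorphic motion.** By Proposition 2.1, the points $0,z_1,\dots,z_{4q}$ are distinct when $\operatorname{Im}s>-2c_0$. With base point $s=i$, their motion extends to a holomorphic motion $h=h_s$ of the plane. Its dilatation is bounded for $s\in\Delta$ (A4). Let $f_*$ and $\Psi$ be the polynomial and the linearizing chart at the base point. Then

$$z_j=h\Psi(jp+ij/q),\qquad1\le j\le4q .$$

Since $h$ follows the critical value, it lifts to a holomorphic motion $h_1$ with $fh_1=hf_*$. The lift fixes $0$ and $1/2$ and follows $z_1,\dots,z_{4q-1}$. Repeating this classical pullback, we obtain motions $h_n$, $n\le q$, with $f^nh_n=hf_*^n$. They have the same dilatation as $h$, fix $0$, and follow $z_1,\dots,z_{3q}$.

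Let $X=\mathbb C\setminus\{0,z_1,\dots,z_{2q}\}$ at the base point. The points $jp+ij/q$, $q<j\le2q$, have height in $(1,2]$, and their real parts represent all classes modulo $q$. So if $\xi$ has height $3$, there are two punctures whose distances from $\Psi(\xi)$ and from each other are $\asymp|\Psi'(\xi)|$. The pullback by $\Psi$ of the hyperbolic metric of $X$ therefore has density at least $c$ at height $3$. By (A3), its density on $\mathbb H_3$ is at least $1/(\operatorname{Im}\xi+C)$.

The maps $(h_n^{-1}h)^{\pm1}$ are isotopic to the identity on $X$, so they move points by a bounded distance (A4). Hence there is an absolute $L$ such that

$$(h_n^{-1}h)^{\pm1}\Psi(\xi)=\Psi(\xi_n^\pm)\qquad(\operatorname{Im}\xi\ge L).\tag{3.1}$$

Here $\xi_n^\pm\in\mathbb H_3$ depends continuously on $(s,\xi)$ and lies at bounded hyperbolic distance from $\xi$.

**3.3.2 The moved disk.** Let $\theta$ be a chart on $\mathbb H$ with image $h\Psi(\mathbb H_1)$, and let $k=\theta^{-1}h\Psi:\mathbb H_1\to\mathbb H$. The map $k$ is quasiconformal, with bounded dilatation. By (3.1), for $n\le q$ the map $f^n$ is injective on $h\Psi(\mathbb H_L)$. In the chart $\theta$ it is given there by

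$$G_n(k(\xi))=k(\xi_n^++np+in/q).\tag{3.2}$$

At $i\infty$, $G_n-\mathrm{id}$ tends to $nq\tau$. This is clear modulo $q$, and the equality follows by continuity from $s=i$.

Put $\ell(x)=\operatorname{Im}k(x+iL)$ and $M=\max\ell$. We claim that

$$\ell(x)\asymp1 .\tag{3.3}$$

The harmonic function $\operatorname{Im}(G_n-\mathrm{id})$ is bounded on $k(\mathbb H_L)$ and is at least $-M$ on its boundary. So it is at least $-M$ throughout. Choose $x$ with $\ell(x)=M$. By quasisymmetry (A4) there is an absolute $L'$ with $\operatorname{Im}k(x+iL')\ge2M$. By (3.2) and quasisymmetry,

$$\ell(x+np)\asymp\operatorname{Im}G_n(k(x+iL'))\ge M .$$

The integers $np$ cover all classes modulo $q$, so $\ell\asymp M$ everywhere. Moreover $\ell(j)\asymp k(j+1+i)-k(j+i)$, and these boundary increments add up to $q$ over a period. This proves (3.3).

Consequently $k(\mathbb H_L)\supset\mathbb H_C$, and $\operatorname{Im}k(x+it)\to\infty$ uniformly as $t\to\infty$. For $t\ge L$ and $|x-x'|\le1$ we also get

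$$k(x+it)=k(x'+iL)+O_t(1),\qquad G_n(k(x+it))=k(x+np+iL)+O_t(1).\tag{3.4}$$

By the maximum principle, $\operatorname{Im}(G_n-\mathrm{id})=O(1)$ and $G_q-\mathrm{id}-pq=O(1)$.

**3.3.3 Averaging.** As for circle maps [He], put

$$Z=\frac1q\sum_{n=0}^{q-1}(G_n-nq\tau).$$

The imaginary part of $Z-\mathrm{id}$ is bounded, so $Z$ is univalent on a half plane $\mathbb H_C$ (A2). One has

$$ZG_1-Z-q\tau=q^{-1}(G_q-\mathrm{id}-q^2\tau)=O(1/q).$$

By (3.4), $Z(k(x+it))-x$ differs by $O_t(1)$ from $q^{-1}\sum_{j=0}^{q-1}\big(k(x+j+iL)-x-j\big)$. This last function of $x$ is $1$–periodic, with bounded oscillation and bounded imaginary part.

Compose $\theta Z^{-1}$ with a suitable translation of bounded imaginary part. We obtain a chart $\vartheta$ on $\mathbb H$ such that

$$f^n\vartheta(\xi)=\vartheta(\xi_n),\qquad\xi_n=\xi+nq\tau+O(1)\qquad(n\le q,\ \operatorname{Im}\xi\ge C),\tag{3.5}$$

$$h\Psi(x+it)=\vartheta(\kappa_t(x)),\qquad\kappa_t(x)=x+O_t(1)\qquad(t\ge C).\tag{3.6}$$

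The height of $\kappa_t$ tends uniformly to infinity with $t$.

**3.3.4 Holomorphic dependence on the parameter.** The chart $\vartheta$ need not be holomorphic in $s$, so we modify it. Fix $t_1$ with $\operatorname{Im}\kappa_{t_1}\ge1$, and then fix a much larger $t_2$. For $z\in h\Psi(\mathbb H_{t_2})\cup\{0\}$ set

$$\Phi_s(z)=z\exp\Big\{\frac1q\sum_{n=0}^{q-1}\Big[\log\frac{f^n(z)}{\lambda^nz}-\frac1q\int_0^q\log\Big(1-\frac{f^n(z)}{h\Psi(x+it_1)}\Big)dx\Big]\Big\},$$

with logarithms vanishing at $z=0$. By (3.5) and (3.6) this is well defined. It is holomorphic in $(s,z)$. With the function $\Lambda$ of Appendix 2,

$$\log\frac{\Phi_s(\vartheta(\xi))}{\tilde\vartheta'(0)e(\xi/q)}=\frac1q\sum_{n=0}^{q-1}\Big[\frac{2\pi i}q(\xi_n-\xi-nq\tau)+\frac1q\int_0^q\Lambda(\xi_n,\kappa_{t_1}(x))\,dx\Big].$$

Let $\xi$ have a fixed large height. Reordered modulo $q$, the points $\xi_n$ are the values on unit intervals of a step function of the form $x+O(1)$. By Lemma A2.1 the right side is $O(1/q)$. The maximum principle gives

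$$\Phi_s(\vartheta(\xi))=\tilde\vartheta'(0)\,e\big((\xi+O(1))/q\big)\qquad(\operatorname{Im}\xi\ge C).$$

Define a holomorphic function $S$ by $e^S=e^{-C_1/q}\Phi_s(h\Psi(it_3))$, where $t_3$ and then $C_1$ are large absolute constants. By (A2), $e^{-S}\Phi_s$ has a univalent inverse $\tilde\psi_s$ on the unit disk. Its Taylor coefficients are holomorphic in $s$, so it is holomorphic in $s$. Moreover $\psi_s(\xi)=\vartheta(\xi+O(1))$, and the image of $\psi_s$ lies in $h\Psi(\mathbb H_L)\cup\{0\}$.

Property (i) now follows from (3.5). At $s=i$ one has $\log|\tilde\theta'(0)|=\operatorname{Re}\mathcal L-2\pi/q$. Each change of chart alters this quantity by $O(1/q)$, which gives (iii).

**3.3.5 Proof of (ii).** Fix a large $t$. Lemma 3.1 at $s=i$ gives $|\Psi(it)-1/2|\lesssim|\Psi(it)-\Psi(it+i)|$. Apply the quasisymmetric map $h_1$, which fixes $1/2$. By (3.1) and (3.6), it sends $\Psi(it)$ and $\Psi(it+i)$ into the image under $\psi_s$ of a fixed compact subset of $\mathbb H$. By (A1),

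$$|\psi_s(\xi)-1/2|\lesssim|\psi_s'(\xi)|\tag{3.7}$$

on any fixed compact subset of $\mathbb H$.

Let $\xi$ have a fixed large height $T$, and suppose that $\psi_s(\xi)\in\Omega$. Choose $n<q$ such that $F_s^n(\xi)$ is bounded modulo $q$. The domain $f^n(\Omega)$ is simply connected and omits $1/2$, and $|(F_s^n)'(\xi)|\asymp1$. By (3.7) and Koebe's theorem, the pullback by $\psi_s$ of the hyperbolic metric of $\Omega$ has density at least $c$ at $\xi$.

In the coordinate $\xi$, the hyperbolic metric of the disk $|w|<e^{2\pi C/q}$ has density at most $1/(\operatorname{Im}\xi+C)$. Compare the two metrics by (A3), on the component of $\{|w|<e^{-2\pi T/q}\}\cap\tilde\psi_s^{-1}(\Omega)$ which contains $0$. The inequality at $w=0$ is (ii).

**3.3.6 Proof of (iv).** The formula $J(h\Psi(\xi))=h_q\Psi(\xi-i)$ defines a univalent branch of $f^{-q}$ on the whole image of $\theta$. For $2q\le j<3q$ it sends $z_{j+q}$ to $z_j$. By (3.3), the $\theta$–coordinates of these two points have height $\asymp1$ and mutual distance $\asymp1$. Such a pair lies within bounded distance of every real number.

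Suppose that (iv) fails for some $T$ along a sequence of fractions. Then $q\to\infty$. By (A2) our changes of chart have derivative $\asymp1$. So, after real translations, $G_q-\mathrm{id}-pq$ tends to $0$ on a fixed disk. Normalize $\theta$ at the center of that disk by an affine map, and apply the same affine map to $J\theta$. Along a subsequence, both functions converge locally uniformly on $\mathbb H$ to the same univalent function. This is incompatible with $J(z_{j+q})=z_j$. $\square$

## 4. A uniform normal form

In this section $|s|\le c_0/2$ and $\operatorname{Im}\xi\ge C$. A prime denotes $\partial_\xi$. Write

$$F_s^q(\xi)=\xi+pq+D(\xi,s),\qquad D(\xi,s)=D_0(\xi)+sD_1(\xi,s).$$

The function $D$ is bounded and $q$–periodic, and it tends to $s$ at $i\infty$. By (A5), $D_0$ vanishes to order exactly $q$ at $w=0$, so $|D_0|\lesssim|e(\xi)|$. Since the iterates commute,

$$D(F_s^n\xi,s)=F_s^n(\xi+D(\xi,s))-F_s^n(\xi).\tag{4.1}$$

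By Cauchy's estimate, the right side is $D(\xi,s)(1+O(1/\operatorname{Im}\xi))$ for $n\le q$, and $D'=O(1/\operatorname{Im}\xi)$. The points $F_s^n\xi=\xi+np+O(1)$ come, modulo $q$, within bounded distance of every point of the horizontal line through $\xi$. So on this line $D$ differs by $O(1/\operatorname{Im}\xi)$ from its mean value $s$. Using this for $|s|=c_0/2$, and then the maximum principle in $s$, we get

$$D_1=1+O(1/\operatorname{Im}\xi).\tag{4.2}$$

**Lemma 4.1.** *One has $|D_0(\xi)|\asymp|e(\xi)|$ above an absolute height.*

*Proof.* Let $\mu(t)$ be the mean of $\log|D_0|$ at height $t$. Let $n(t)$ count the zeros of $D_0$ in $|w|<e^{-2\pi t/q}$, including the $q$ zeros at the origin. By Jensen's formula, $\mu$ is convex with slope $-2\pi n(t)/q$. It is bounded above. By Proposition 3.2 (iv) and the boundedness of $D_0$, it is bounded below at any fixed height. Hence $n(t)\lesssim q$ and $\mu(t)\ge-Ct$ for $t\ge C$.

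By (4.1), a zero of height $t$ produces at least $cq$ zeros of height $t+O(1)$. So only boundedly many of the strips $T/2\le\operatorname{Im}\xi\le2T$, with $T=4^j\ge C$, contain a zero. Choose a strip without zeros, with $T$ as large as needed below but bounded by an absolute constant. Put $\nu=n(T)/q$, so that $1\le\nu\le C$.

On this strip $C-\log|D_0|$ is positive and harmonic. It is $O(T)$ at some point of the central line. By (4.1) it changes by $O(1)$ under each $F_0^n$, $n\le q$. By Harnack's inequality it is $O(T)$ for $|\operatorname{Im}\xi-T|\le T/3$, so its gradient is bounded for $|\operatorname{Im}\xi-T|\le T/4$. Using (4.1) again, and then Cauchy's estimate, we obtain for $|\operatorname{Im}\xi-T|\le T/6$

$$\log|D_0|=\mu(T)-2\pi\nu(\operatorname{Im}\xi-T)+O(1),\qquad D_0'/D_0=2\pi i\nu+O(1/T).$$

Take $s=-ie^{\mu(T)}$, which is small. The term $D_0$ dominates $sD_1$ at height $5T/6$, and $sD_1$ dominates at height $7T/6$. By (4.2) and the argument principle, $D(\cdot,s)$ has $n(T)$ zeros modulo $q$ between these heights. At each of them

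$$D'=-2\pi i\nu s+O(|s|/T)=-2\pi\nu|s|\,(1+O(1/T)).$$

So these zeros are simple, and they give $n(T)$ attracting fixed points of $f^q$. Since $f$ has at most one attracting cycle, $n(T)=q$.

Thus $\log|D_0/e(\xi)|$ is harmonic and bounded above on $\mathbb H_{T/2}$. By Proposition 3.2 (iv) and Harnack's inequality, it is bounded below at height $T$. The minimum principle completes the proof. $\square$

**Proposition 4.2.** *After a change of coordinate independent of $s$, the following holds on an absolute half plane $\mathbb H_T$. With $W=e(\xi)$,*

$$F_s^n(\xi)=\xi+np+O(|s-W|)\qquad(n\le q),\tag{4.3}$$

$$D=(s-W)K,\qquad K=1+O(|s|+|W|).\tag{4.4}$$

*Proof.* By (4.2) and Rouché's theorem, for $\xi$ of large height the equation $D(\xi,s)=0$ has a unique root $s=\sigma(\xi)$. By Lemma 4.1, $|\sigma|\asymp|e(\xi)|$. So $(2\pi i)^{-1}\log\sigma$ is a new coordinate on a half plane, with derivative close to $1$ (A2). We call it $\xi$ again. Now $D$ vanishes exactly when $s=W$, and $\partial_sF_s^n$ is still bounded.

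By (4.1), $F_s^n$ preserves the zeros of $D$. Hence $F_W^n(\xi)-\xi$ is an integer. Letting $\xi\to i\infty$, we see that it equals $np$. This gives (4.3). In particular $K$ is holomorphic and bounded, and $K=1$ at $i\infty$.

Put $\epsilon=|s|+|W|$. By (4.3),

$$(F_s^n)'=1+O(\epsilon),\qquad s-e(F_s^n\xi)=(s-W)(1+O(\epsilon)).$$

So (4.1) gives $K(\xi+np,s)=K(\xi,s)+O(\epsilon)$. The average of the left side over $0\le n<q$ is a bounded holomorphic function of $W$, equal to $1$ at $W=0$. It is therefore $1+O(|W|)$, which proves (4.4). $\square$

From now on, for small $s$, the symbols $\psi_s$, $F_s$, $D$ refer to this coordinate. The change adds a constant to $S$. Increasing $T$ if necessary, we also have $K'=O(|s|+|W|)$ and $\partial_sK=O(1)$.

## 5. Boundary behaviour of the Yoccoz function

### 5.1 Comparison with the linearizing chart

For small $s\in\mathbb H$ define $H=\psi_s^{-1}\Psi_s$ near $i\infty$, with the determination

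$$H(u)=u+\frac q{2\pi i}(\mathcal L-S)+\text{const}+o(1),\tag{5.1}$$

where the constant does not depend on $s$. Then $H(u+q\tau)=F_s(H(u))$, and therefore

$$H(u+s)=H(u)+D(H(u),s).\tag{5.2}$$

**Lemma 5.1.** *There are absolute constants $c_1>0$ and $L\ge1$ such that, for $s\in\mathbb H$ with $|s|\le2c_1$, the map $H$ extends univalently to $\mathbb H_{L|s|}$ with values in $\mathbb H_{T+1}$. It satisfies*

$$|e(H(u))|\lesssim|s|\,(1+1/\operatorname{Im}u).\tag{5.3}$$

*Proof.* Fix $T'$ much larger than $T$. Suppose that $H$ is defined on $\mathbb H_t$, $t\ge|s|$, with values in $\mathbb H_{T'}$. Put $\xi=H(u)$. Differentiating (5.2) gives

$$\frac{(\log\Psi_s)'(u+s)}{(\log\Psi_s)'(u)}=\frac{(\log\psi_s)'(\xi+D)}{(\log\psi_s)'(\xi)}\,(1+D').$$

By (A1), $|D'|\lesssim|s|/\operatorname{Im}u+|D|/(T'-T)$. By (4.4), $|D'|\ge|W|-C|s|$ and $|D|\lesssim|s|+|W|$. For $T'$ large these inequalities imply (5.3).

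If $L$ is large, $c_1$ is small and $t\ge L|s|$, then (5.3) forces $H(\mathbb H_t)\subset\mathbb H_{T'+1}$. So $H$ extends to a larger half plane with values in $\mathbb H_{T'}$. By continuity it extends to $\mathbb H_{L|s|}$. $\square$

**Proposition 5.2.** *If $0<|s|\le c_1$ and $|s|^2\le\operatorname{Im}s$, then*

$$\mathcal L'(\tau)=S'(\tau)+\frac1{q\tau-p}+O(y^{-1/2}).$$

*Proof.* Put

$$V=\frac{\partial_sH-(2\pi is)^{-1}}{H'} .$$

This function is $q$–periodic, and (5.1) gives

$$\mathcal L'-S'-\frac1{q\tau-p}=2\pi iq\,V(i\infty).$$

So we must prove that $|V(i\infty)|\lesssim(\operatorname{Im}s)^{-1/2}$.

Differentiate (5.2) with respect to $u$ and to $s$. This gives

$$R(u):=V(u+s)-V(u)=\frac{\partial_sD+D'/(2\pi is)}{H'(u+s)}-1,$$

where $D$ and its derivatives are evaluated at $H(u)$. By (4.4), the numerator equals

$$\frac Ds\Big(1+\frac{s\,\partial_sK+K'/2\pi i}K\Big)=\frac Ds\big(1+O(|s|+|W|)\big).$$

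Let $\operatorname{Im}u\ge2L|s|$. By (5.2) and Koebe's theorem, $D=sH'(u+s)(1+O(|s|/\operatorname{Im}u))$. With (5.3) we get

$$|R(u)|\lesssim|s|\,(1+1/\operatorname{Im}u).\tag{5.4}$$

Let $\langle V\rangle$ and $\langle R\rangle$ be the averages over the translations $u\mapsto u+j$, $0\le j<q$. They are $1$–periodic and $\langle R\rangle$ vanishes at $i\infty$. Hence $|\langle R\rangle|\lesssim|s|e^{-2\pi\operatorname{Im}u}$ at large height. Put $u_0=2iL|s|$. Cauchy's theorem, applied to the half strip above the segment $[u_0,u_0+s]$, gives

$$V(i\infty)=\frac1s\int_{u_0}^{u_0+s}\langle V\rangle\,du+\frac1s\int_{u_0}^{i\infty}\langle R\rangle\,du.\tag{5.5}$$

By (5.4) the last term is $O(\log(1/|s|))$.

It remains to bound $V$ on the segments $[u_0+j,u_0+j+s]$. The chart $\psi_s$ omits $1/2$. By (A1) and Lemma 3.1, at $u_0$ we have

$$1\le\operatorname{Im}H-T\lesssim|s|\,|H'|.\tag{5.6}$$

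By (4.3) the same holds at the points $u_0+nq\tau=u_0+np+ns/q$, $0\le n<q$. By the theorems of Harnack and Koebe, it holds on all the segments.

For a fixed $u$ on one of them, $H(u)$ is holomorphic in the parameter on the disk of radius $\frac12\operatorname{Im}s$ about $s$, with values in $\mathbb H_T$. Schwarz's lemma gives $|\partial_sH|\lesssim(\operatorname{Im}H-T)/\operatorname{Im}s$. By (5.6),

$$|V|\lesssim\frac{|s|}{\operatorname{Im}s}+1\lesssim(\operatorname{Im}s)^{-1/2}.$$

The result follows from (5.5). $\square$

### 5.2 Passing from one convergent to the next

**Proposition 5.3.** *If $|s|\le1$ and $\operatorname{Im}s\ge0$, then $|S'_{p/q}(\tau)|\lesssim q$.*

*Proof.* Let $p/q$ and $P/Q$ be consecutive convergents, so that $Q\ge q$ and $|P/Q-p/q|=1/(qQ)$. We shall prove that

$$|S'_{P/Q}-S'_{p/q}|\lesssim Q\qquad\text{for }|\tau-P/Q|\le2/Q^2,\ y\ge0.\tag{5.7}$$

This suffices. Indeed $S_{p/1}$ is constant, and a point within $q_N^{-2}$ of $p_N/q_N$ is within $2q_n^{-2}$ of each earlier convergent $p_n/q_n$. So we may add the estimates (5.7), and $\sum_{n\le N}q_n\lesssim q_N$.

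The function $v=\operatorname{Re}(S_{P/Q}-S_{p/q})$ is harmonic on

$$\Delta'=\{|\tau-P/Q|<3/Q^2,\ y>-c_0/Q^2\}.$$

Put $\tau_0=P/Q+i/Q^2$. By Harnack's inequality, (5.7) follows from

$$v(\tau)\ge v(\tau_0)-C/Q\qquad(\tau\in\Delta').\tag{5.8}$$

Let $M$ be a large absolute constant. We distinguish two cases.

*(a) $Q>Mq$.* Let $s_0$ and $s$ be the parameters of $\tau_0$ and $\tau$ relative to $p/q$. Then $|s_0|\asymp q/Q$ is small and $|s-s_0|\le4|s_0|^2$. Put $t=(2\pi i)^{-1}\log(s/s_0)=O(|s_0|)$. By (4.4),

$$D(\xi+t,s)=D(\xi,s_0)\,(1+O(|s_0|)).$$

Let $H$ be the map of Lemma 5.1 at $s_0$. For $\operatorname{Im}u\ge2L|s_0|$, equation (5.2) and Koebe's theorem give

$$f_\tau^q\,\psi_s(H(u)+t)=\psi_s(H(u')+t),\qquad u'=u+s_0+O(|s_0|^2).$$

In $\lceil Q/q\rceil$ such steps the height decreases by at most $O(|s_0|)$. So for a large absolute $L'$, the map $f_\tau^Q$ is injective on

$$\Omega=\psi_s\big(H(\mathbb H_{L'|s_0|})+t\big)\cup\{0\}.$$

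By (5.1),

$$\log\operatorname{rad}\Omega=\operatorname{Re}\big(\mathcal L(\tau_0)+S_{p/q}(\tau)-S_{p/q}(\tau_0)\big)+O(1/Q).$$

Parts (ii) and (iii) of Proposition 3.2, applied to $P/Q$, now give (5.8).

*(b) $Q\le Mq$.* We use the charts of Proposition 3.2. By (i), $f^Q$ is injective on the image of $\mathbb H_{CM}$ under the chart of $p/q$. Also $f^q$ is injective on the image of the chart of $P/Q$. Applying (ii) to both fractions gives $|v|\lesssim1/Q$, and (5.8) follows. $\square$

Propositions 5.2 and 5.3 give the following.

**Corollary 5.4.** *There is an absolute $c_2\in(0,1)$ such that, in each horodisk $|q\tau-p|^2\le c_2y$,*

$$\mathcal L'(\tau)=\frac1{q\tau-p}+O(y^{-1/2}).$$

## 6. The complex Brjuno function

### 6.1 The derivative of $\mathcal B$

The *Ford disks* $\{|q\tau-p|^2<y\}$ are pairwise disjoint. The next estimate is a complex counterpart of the estimates for local averages of $B$ in [BM, JM].

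**Proposition 6.1.** *In the Ford disk of $p/q$ one has $i\mathcal B'(\tau)=(q\tau-p)^{-1}+O(y^{-1/2})$. Outside all Ford disks one has $\mathcal B'(\tau)=O(y^{-1/2})$.*

*Proof.* Put $t=q(qx-p)$. If $p/q$ is the $n$–th convergent of $x$, then $\beta_n=|t|/q$ and $\beta_{n-1}=(1-\nu|t|)/q$, where $\nu=q_{n-1}/q\in[0,1]$. The two finite expansions of $p/q$ give one value $\nu_\pm$ for each sign of $t$. The fraction $p/q$ is a convergent of $x$ exactly when $|t|<1/(1+\nu_\pm)$. Thus

$$B(x)=\sum_{p/q}\frac1q\,b_{p/q}(t),\qquad b_{p/q}(t)=(1-\nu_\pm|t|)\log\frac{1-\nu_\pm|t|}{|t|}$$

in that range, and $b_{p/q}=0$ elsewhere. The function $b_{p/q}(t)-\log^+(1/|t|)$ is absolutely continuous and supported in $[-1,1]$. Its derivative is $O(\log(2/|t|))$, hence bounded in $L^4$.

By (1.2), the contribution of $p/q$ to $i\mathcal B'$ is

$$\frac{iq}\pi\int\frac{b_{p/q}(t)}{(t-s)^2}\,dt .$$

Call $p/q$ *near* if $|s|\le2$, and *far* otherwise. A far fraction contributes $O(q/|s|^2)$. For a near fraction we use

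$$\frac i\pi\int\frac{\log^+(1/|t|)}{(t-s)^2}\,dt=\frac1s-\frac i{\pi s}\log\frac{1-s}{1+s}.$$

We treat the remaining part by integration by parts and Hölder's inequality. The contribution is then $q/s+O(q(\operatorname{Im}s)^{-1/4})$.

Fractions with $Q\le q<2Q$ are at least $1/(4Q^2)$ apart. So the far ones contribute $O(Q\min(1,Q^{-2}y^{-1}))$ in total. There are boundedly many near ones, and they occur only if $Q^2y\le2$. Summing over powers $Q$ of two gives

$$i\mathcal B'(\tau)=\sum_{p/q\text{ near}}\frac1{q\tau-p}+O(y^{-1/2}).$$

Two distinct fractions satisfy

$$1\le q\,|q'\tau-p'|+q'\,|q\tau-p|.\tag{6.1}$$

Consider the near fractions with $\rho\le|q\tau-p|<2\rho$. They have $q\le2/\rho$, and by (6.1) all but one have $q\ge1/(4\rho)$. So their number is bounded. Hence the terms with $|q\tau-p|\ge y^{1/2}$ add up to $O(y^{-1/2})$. The only possible remaining term is that of the Ford disk containing $\tau$. $\square$

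### 6.2 Proof of Theorem 1.1

Let $E=\mathcal L'-i\mathcal B'$. Let $\mathcal G$ be the union of the horodisks of Corollary 5.4 and the half plane $y\ge1/c_2$. The function $E$ decays exponentially at $i\infty$. By Corollary 5.4 and Proposition 6.1,

$$|E|\lesssim y^{-1/2}\quad\text{on }\mathcal G .$$

We extend this bound to $\mathbb H$ by an argument familiar from the theory of dominating sets [Lu]. The set $\mathcal G$ is invariant under $\mathrm{SL}(2,\mathbb Z)$. So every $\tau$ lies within an absolute hyperbolic distance $\rho\ge1$ of the center of a hyperbolic unit disk contained in $\mathcal G$.

Since $B$ is integrable on a period and $\operatorname{Re}\mathcal L$ is bounded above, we have $|E|\lesssim y^{-2}$ for $y\le1$. Hence for every $\varepsilon>0$

$$M_\varepsilon=\sup_{\mathbb H}\ y^{1/2}\min(1,y/\varepsilon)^2\,|E|<\infty .$$

Over bounded hyperbolic distances, the weight in this supremum changes by a bounded factor, independent of $\varepsilon$. Apply Hadamard's three circles theorem to the circles of hyperbolic radii $1$, $\rho$, $\rho+1$ about the centers above. This gives $M_\varepsilon\le CM_\varepsilon^{1-\alpha}$ with an absolute $\alpha>0$. So $M_\varepsilon$ is bounded independently of $\varepsilon$, and $|E|\lesssim y^{-1/2}$ on $\mathbb H$.

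Join two points at distance $\delta$ by two vertical segments and one horizontal segment lying a distance $\delta$ above the higher point. The integral of $E$ along this path is $O(\delta^{1/2})$. Thus $\mathcal L-i\mathcal B$ is $1/2$–Hölder. Its real part is $\log|U|+\operatorname{Im}\mathcal B$, whose non-tangential limit at a Brjuno number is $\Upsilon$. $\square$

### 6.3 Proof of Theorem 1.2

By Theorem 1.1 it suffices to treat $A=\operatorname{Im}(i\mathcal B)$. Put $\delta=|\tau-p/q|\le q^{-2}$. We integrate $i\mathcal B'(\zeta)-(q\zeta-p)^{-1}$ along the polygonal path with vertices

$$p/q,\qquad p/q+i\delta,\qquad\operatorname{Re}\tau+i\delta,\qquad\tau .$$

By Proposition 6.1 the integrand is $O((\operatorname{Im}\zeta)^{-1/2})$, except for an additional term $(q'\zeta-p')^{-1}$ inside the Ford disk of each $p'/q'\ne p/q$. The first part contributes $O(\delta^{1/2})$. In particular $A(\zeta)-q^{-1}\arg(\zeta-p/q)$ has a vertical limit $a_{p/q}$ at $p/q$.

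If $q'\le\delta^{-1/2}/4$, then (6.1) bounds the additional term by $2q\le2\delta^{-1/2}$ on the whole path. If $q'>\delta^{-1/2}/4$, it is at most $4\delta^{-1/2}$ on the horizontal segment. On a vertical segment, the imaginary part of its integral is at most $\pi/(2q')$ in modulus. A vertical line meets boundedly many Ford disks with $q'$ in a given dyadic range. So all these contributions add up to $O(\delta^{1/2})$. $\square$

## A1. Appendix 1: Classical tools

We refer to [Du] for univalent functions, to [AIM] for quasiconformal maps, and to [Mi] for dynamics.

**(A1) Distortion.** If $\psi$ is a chart on $\mathbb H_T$, then $\log\psi$ is univalent. Koebe's theorems give

$$|(\log\psi)''/(\log\psi)'|\lesssim(\operatorname{Im}\xi-T)^{-1},\qquad|\psi(\xi)-b|\ge\tfrac12(\operatorname{Im}\xi-T)\,|\psi'(\xi)|$$

for every omitted value $b$. Also, $|\psi'|$ varies by a bounded factor on sets of bounded Euclidean and hyperbolic diameter.

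**(A2) Changes of chart.** Let $Z-\mathrm{id}$ be holomorphic and $q$–periodic on $\mathbb H_T$, with $|\operatorname{Im}(Z-\mathrm{id})|\le M$. Then $Z'=1+O(M/(\operatorname{Im}\xi-T))$. Hence $Z$ is univalent on $\mathbb H_{T+CM}$, and the image of this half plane contains $\mathbb H_{T+(C+1)M}$.

**(A3) Comparison of metrics.** Let $\rho_1,\rho_2$ be conformal metrics of curvature $-1$ on a domain. If $\liminf\rho_1/\rho_2\ge1$ at the boundary, punctures included, then $\rho_1\ge\rho_2$. This is the maximum principle for the equation $\Delta\log(\rho_1/\rho_2)=\rho_1^2-\rho_2^2$.

**(A4) Quasiconformal maps.** A holomorphic motion of a subset of the sphere over a disk extends to the sphere [Sl]. Its dilatation is bounded in terms of the hyperbolic distance to the base point.

A quasiconformal map of the plane, or between half planes and fixing $\infty$, is quasisymmetric. A quasiconformal self-map of a finitely punctured hyperbolic sphere which is isotopic to the identity has a lift that fixes the ideal boundary. This lift moves points by a bounded hyperbolic distance. All these bounds depend only on the dilatation.

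**(A5) Quadratic polynomials.** A quadratic polynomial has at most one attracting cycle in $\mathbb C$. If its critical orbit is finite, every cycle is repelling or superattracting. For $\tau=p/q$ one has $f^q(z)=z+az^{q+1}+\cdots$ with $a\ne0$.

## A2. Appendix 2: A consequence of Grunsky's inequality

Let $\vartheta$ be a chart on $\mathbb H$. For $\operatorname{Im}\xi>\operatorname{Im}\xi'>0$ put

$$\Lambda(\xi,\xi')=\log\frac{\vartheta(\xi)}{\tilde\vartheta'(0)e(\xi/q)}-\log\Big(1-\frac{\vartheta(\xi)}{\vartheta(\xi')}\Big),$$

both logarithms vanishing at $\xi=i\infty$.

**Lemma A2.1.** *Let $\Gamma_1,\Gamma_2:\mathbb R\to\mathbb H$ be measurable and commute with translation by $q$. Assume that $|\Gamma_j(x)-x|\le M$, that $\operatorname{Im}\Gamma_2\ge1$, and that $\inf\operatorname{Im}\Gamma_1\ge\sup\operatorname{Im}\Gamma_2+2$. Then*

$$\frac1{q^2}\int_0^q\!\!\int_0^q\Lambda(\Gamma_1(x),\Gamma_2(x'))\,dx\,dx'=O_M(1/q).$$

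*Proof.* For a map $\Gamma$ of this kind, with height at least $1$, put $\hat\Gamma(m)=q^{-1}\int_0^qe(m\Gamma(x)/q)\,dx$. We first show that

$$\sum_{m\ge1}\frac{|\hat\Gamma(m)|^2}m=O_M(1/q).\tag{A2.1}$$

Let $\varphi(\xi)=\sum_{m\ge1}\varphi_me(m\xi/q)$ with $\sum m|\varphi_m|^2=1$. Its Dirichlet integral over a period is $\pi$, and its mean on horizontal lines is $0$. By the mean value inequality,

$$|\varphi(\Gamma(x))-\varphi(x+i)|^2\le C(M)\iint_{\xi\in\mathbb H,\ |\xi-x|\le M+2}|\varphi'|^2 .$$

Averaging in $x$ and using the Cauchy–Schwarz inequality gives $\sum\varphi_m\hat\Gamma(m)=O_M(q^{-1/2})$. Then (A2.1) follows by duality.

With $w=e(\xi/q)$ and $w'=e(\xi'/q)$ one has

$$\Lambda=\sum_{m\ge1}\frac1m\Big(\frac w{w'}\Big)^m+\sum_{m,n\ge1}\gamma_{mn}w^mw'^n,$$

where the $\gamma_{mn}$ are the Grunsky coefficients of $\tilde\vartheta'(0)/\tilde\vartheta(1/\cdot)$. Grunsky's inequality ([Du], Chapter 4) reads

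$$\Big|\sum\gamma_{mn}a_mb_n\Big|^2\le\sum\frac{|a_m|^2}m\,\sum\frac{|b_n|^2}n .$$

Together with (A2.1), it shows that the mean of the double series is $O_M(1/q)$.

The mean of the first series is $\sum\hat\Gamma_1(m)\hat\Gamma_2(-m)/m$. Put $T=\sup\operatorname{Im}\Gamma_2+1$ and apply (A2.1) to $\Gamma_1(x)-iT$ and to $iT-\Gamma_2(-x)$. The Cauchy–Schwarz inequality gives the same bound. $\square$
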